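\documentclass[11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{\bf Non-uniqueness at the uniqueness threshold via sprinkling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hutchcroft and Pan studied percolation at the uniqueness threshold $p_u$ on groups with an amenable $wq$-normal subgroup $H$ of exponential growth, such as lamplighter groups. We revisit their theorem that there is not a unique infinite cluster at $p_u$.
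\begin{itemize}
\item We give a short, elementary proof, in which a second moment estimate replaces the sharpness of the phase transition. It applies whenever $H$ grows exponentially at all large scales. A brief further argument treats growth along a subsequence when the relevant generators normalize $H$.
\item The original statement allows growth along a subsequence with no such condition. We show that it is false in that generality, by constructing a one-ended Cayley graph with $p_u=1$.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $G$ be a Cayley graph of a finitely generated group, with identity $o$. In \textbf{Bernoulli bond percolation} $G_p$, the edges of $G$ are \textbf{open} independently with probability $p$, and the components of the open subgraph are called \textbf{clusters}. We write $K_x$ for the cluster of $x$ and $\tau_p(x,y)=\P_p(x\leftrightarrow y)$ for the probability that $y\in K_x$. The \textbf{uniqueness threshold} $p_u$ is the infimum of those $p$ for which there is almost surely exactly one infinite cluster.

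What happens at $p_u$ depends on the group. Uniqueness holds there for nonamenable planar graphs \cite{BS01}, and fails for Kazhdan groups \cite{LS} and nonamenable products \cite{Peres,GTD}. Hutchcroft and Pan \cite{HP} found many more examples by studying how clusters intersect a subgroup. Their leading example is the following.

\begin{theorem}\label{thm:lamp}
If $\Lambda$ is a finitely generated nonamenable group, then no Cayley graph of $\Z_2\wr\Lambda$ has a unique infinite cluster at $p_u$.
\end{theorem}

The purpose of this paper is to give a simple proof of the general theorem behind this example.

\subsection{Obstacles to uniqueness}

We use the terminology of \cite{HP}. A cluster is \textbf{$A$-infinite} if it contains infinitely many points of the set $A$, and $p_u(A;G)$ is the infimum of those $p$ for which there is a.s.\ exactly one such cluster. A countable group $\Gamma$ is an \textbf{obstacle to uniqueness} if, for every Cayley graph $G$ of every finitely generated group $\tilde\Gamma\supseteq\Gamma$, the number of $\Gamma$-infinite clusters at $p_u(\Gamma;G)$ is a.s.\ different from one.

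An infinite subgroup $H$ of $\Gamma$ is \textbf{$wq$-normal} \cite{Popa} if for every subgroup $I$ with $H\subseteq I\subsetneq\Gamma$ there is $g\in\Gamma\setminus I$ with $|I\cap gIg^{-1}|=\infty$. Infinite normal subgroups have this property.

\begin{theorem}[Main theorem]\label{thm:main}
Let $H$ be an amenable $wq$-normal subgroup of a countable group $\Gamma$, and let $S\subseteq\Gamma$ be finite. Suppose that either
\begin{enumerate}
\item[(i)] $\liminf_{n\to\infty}|S^n\cap H|^{1/n}>1$, or
\item[(ii)] $\limsup_{n\to\infty}|S^n\cap H|^{1/n}>1$ and $S$ normalizes $H$.
\end{enumerate}
Then $\Gamma$ is an obstacle to uniqueness. In particular, so is every finitely generated amenable group of exponential growth.
\end{theorem}

Theorem \ref{thm:lamp} follows from case (i), with $H$ the group of lamp configurations. Indeed, for a standard generating set $S\ni o$, walking along a geodesic of length $n$ and back while switching lamps gives $|S^{3n}\cap H|\geq2^n$.

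\medskip
\noindent\textbf{About the proof.}
As in \cite{HP}, there are two halves. We show that uniqueness at $p$ yields an $H$-infinite cluster at some $q<p$, and that such a cluster yields uniqueness above $q$.

In \cite{HP}, the first half follows the argument of \cite{H16} and needs a relative sharpness theorem, which is derived from the OSSS inequality. We keep from \cite{H16} the idea of chaining connections by Harris's inequality, but then grow an $H$-infinite cluster directly. We do so by sprinkling, in the spirit of \cite{GM}, and by Chebyshev's inequality. The point is that there are exponentially many targets at distance $n$, and each can be reached through a set of only $O(n)$ vertices. Translates of such small sets seldom overlap. Only case (ii) calls for a sharpness argument, and there we adapt a coupling of Vanneuville \cite{V}.

The second half is proved in \cite{HP} using locally unimodular random graphs, the magic lemma of Benjamini and Schramm, Tim\'ar's theorem on neighbouring clusters, and transfinite induction. We need none of these. We run the count of Burton and Keane \cite{BK} against a sparse random subset of $H$, glue cosets by Harris's inequality and a zero-one law as in \cite{HP}, and finish with an argument of H\"aggstr\"om and Peres \cite{HaPe}.

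\subsection{The growth hypothesis}

Theorem 1.13 of \cite{HP} assumes only that $\limsup|S^n\cap H|^{1/n}>1$. Theorem \ref{thm:main} therefore omits one case of the printed statement: the growth is exponential along a subsequence only, and $S$ does not normalize $H$. In that case the statement is false.

\begin{theorem}[A subsequence does not suffice]\label{thm:example}
There exist a group $\Gamma$ with a finite generating set $S$ and a locally finite $wq$-normal subgroup $H$ such that $\limsup|S^n\cap H|^{1/n}>1$ and the Cayley graph has $p_u=1$. In particular, there is a unique infinite cluster at $p_u$.
\end{theorem}

The step of \cite{HP} that fails is Lemma 5.5, which is used to prove relative sharpness. It implies that
\[
\P_p(|K_o\cap H\gamma^{-1}|\geq2)\leq2\,\P_p(|K_o\cap H|\geq2)
\]
for every $\gamma$ and every $p$ below the threshold for $H$-infinite clusters. In the free group on $a,b$, take $H=\langle b^{-k}ab^k\rangle$, $\gamma=b^k$ and $0<p<1$. The left side is at least $p^{k+1}$ and the right side is at most $4p^{2k+1}/(1-p)$, which is smaller for large $k$. The proof of the lemma treats $H$ and its conjugate $\gamma^{-1}H\gamma$ as interchangeable, which is harmless when $H$ is normal in the ambient group.

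The group in Theorem \ref{thm:example} is one-ended, so it also gives a negative answer to the question of Benjamini and Schramm \cite{BS96} whether one-ended transitive graphs have $p_u<1$.

\medskip
\noindent\textbf{Organization.}
Sections \ref{sec:unique} and \ref{sec:growth} contain the whole proof of Theorem \ref{thm:main}. Section \ref{sec:example} proves Theorem \ref{thm:example} and plays no part in that proof.

\section{From existence to uniqueness}\label{sec:unique}

In this section and the next, $G$ is a Cayley graph of a finitely generated group $\tilde\Gamma\supseteq\Gamma\supseteq H$, which acts on $G$ by left multiplication. Recall that percolation is ergodic under every infinite subgroup of $\tilde\Gamma$.

\begin{prop}\label{prop:unique}
Let $H$ be amenable and $wq$-normal in $\Gamma$, and let $0<q<q'<1$. If $G_q$ has an $H$-infinite cluster with positive probability, then $G_{q'}$ has a unique $\Gamma$-infinite cluster a.s.
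\end{prop}

\begin{proof}
\emph{Step 1: $G_q$ has a unique $H$-infinite cluster.}
The number of $H$-infinite clusters is a.s.\ constant. It is not two, since opening finitely many edges would merge the two. Suppose that it is at least three. With positive probability some fixed ball then has three neighbours lying in distinct $H$-infinite clusters of the configuration outside the ball. Join these neighbours by an open tree through the ball, and close all other edges touching the ball. This shows that for some vertex $v$, with probability $\delta>0$, deleting $v$ splits its cluster into at least three $H$-infinite pieces.

Let $Y$ contain each element of $H$ independently with probability $\delta/5$. Every $H$-infinite piece meets $Y$ a.s. Hence there is a finite set $Q\subseteq H$ such that, with probability at least $\delta/2$, three of the pieces meet $Y\cap Q$. By amenability there is a finite nonempty $F\subseteq H$ with $|FQ|\leq2|F|$.

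Take a minimal open forest joining all pairs of points of $Y\cap FQ$ that are connected in $G_q$. Its leaves lie in $Y\cap FQ$. For each $h\in F$, the vertex $hv$ has degree at least three in this forest with probability at least $\delta/2$. A finite forest has at least as many leaves as vertices of degree at least three. Taking expectations gives $\delta|F|/2\leq2\delta|F|/5$, a contradiction.

\emph{Step 2: this cluster is $\Gamma$-equivariant.}
For $g\in\Gamma$, let $C_g$ be the unique $gH$-infinite cluster of $G_q$. The equivalence relation ``$C_g=C_{g'}$ a.s.'' on $\Gamma$ is left-invariant, so its classes are the left cosets of a subgroup $I\supseteq H$. Suppose that $I\cap gIg^{-1}$ is infinite. Each $j$ in this subgroup has $C_j=C_o$ and $C_{jg}=C_g$ a.s., so $\P_q(C_o=C_g)\in\{0,1\}$ by ergodicity. By Harris's inequality,
\[
\P_q(C_o=C_g)\geq\P_q\bigl(|K_o\cap H|=\infty,\ o\leftrightarrow g,\ |K_g\cap gH|=\infty\bigr)>0.
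\]
Thus $g\in I$. Since $H$ is $wq$-normal, $I=\Gamma$. Writing $C=C_o$, the law of $(G_q,C)$ is therefore $\Gamma$-invariant.

\emph{Step 3: every $\Gamma$-infinite cluster of $G_{q'}$ contains $C$.}
Write $G_{q'}=G_q\cup\eta$, where $\eta$ is an independent Bernoulli percolation. For a $\Gamma$-infinite cluster $K$ of $G_{q'}$, let $M(K)$ be the set of vertices of $K$ closest to $C$ in $G$. We claim that a.s.\ all these sets are infinite. Fix a $\Gamma$-equivariant map $\phi:\tilde\Gamma\to\Gamma$. Whenever $M(K)$ is finite, let each point of $K\cap\Gamma$ spread unit mass evenly over $\phi(M(K))$. The points of $\phi(M(K))$ then receive infinite mass. By invariance, the expected mass received by an element of $\Gamma$ equals the expected mass it sends, which is at most one. This proves the claim.

Now fix $r\geq1$ and let $N=\{x:d(x,C)<r\}$. Condition on $G_q$ and on the restriction of $\eta$ to the edges not touching $N$. This determines the countably many clusters of $G_{q'}\setminus N$. Almost surely, each of them that has infinitely many neighbours in $N$ is joined to $N$ by an edge of $\eta$. By the claim, no $\Gamma$-infinite cluster of $G_{q'}$ is at distance exactly $r$ from $C$. As $r\geq1$ was arbitrary, the proof is complete.
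\end{proof}

\section{Exponential growth lowers the parameter}\label{sec:growth}

In this section we prove the other half of the theorem, which uses neither amenability nor $wq$-normality.

\begin{prop}\label{prop:growth}
Suppose that $H$ and $S$ satisfy (i) or (ii), and that $\inf_{x\in\Gamma}\tau_p(o,x)>0$. Then at some parameter smaller than $p$ there is an $H$-infinite cluster with positive probability.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} given Proposition \ref{prop:growth}]
Suppose that there is a unique $\Gamma$-infinite cluster at $p=p_u(\Gamma;G)$. By Harris's inequality, $\tau_p(o,x)\geq\P_p(|K_o\cap\Gamma|=\infty)^2>0$ for all $x\in\Gamma$. Propositions \ref{prop:growth} and \ref{prop:unique} then give a unique $\Gamma$-infinite cluster at a parameter smaller than $p$, a contradiction.
\end{proof}

We now prepare for the proof of Proposition \ref{prop:growth}. Let $a=\frac12\inf_{x\in\Gamma}\tau_p(o,x)$. After adding $o$ to $S$ and replacing $S$ by a large power, we may assume that the sets $B_n=S^n\cap H$ satisfy
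\begin{equation}\label{eq:growth}
|B_n|\geq(9/a^2)^n
\end{equation}
for all large $n$ in case (i), and for infinitely many $n$ in case (ii).

Since $S$ is finite, we can choose a ball $U$ around $o$, and then $q\in(0,p)$, such that $\P_q(o\leftrightarrow s\text{ in }U)\geq a$ for all $s\in S$. Given $n$ and $g\in B_n$, write $g=s_1\cdots s_n$ with $s_i\in S$ and put $U_g=\bigcup_{i=0}^{n-1}s_1\cdots s_iU$. By Harris's inequality,
\begin{equation}\label{eq:tube}
\P_q(o\leftrightarrow g\text{ in }U_g)\geq a^n,\qquad\text{while}\qquad|U_g|\leq n|U|.
\end{equation}

\subsection{Growth at all scales}

Couple all parameters by giving the edges independent uniform labels in $[0,1]$, an edge being $t$-open if its label is at most $t$. Let $K^t$ be the $t$-open cluster of $o$.

\begin{lemma}[Sprinkling]\label{lem:sprinkle}
Let $q\leq t<t+\eps\leq1$ and $n,N\geq1$. On the event $|K^t\cap H|\geq N$,
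\[
\P\Bigl(|K^{t+\eps}\cap H|<\tfrac12\eps a^n|B_n|\Bigm|K^t\Bigr)\leq\frac{4n^2|U|^2}{\eps a^nN}.
\]
\end{lemma}

\begin{proof}
We work conditionally on $K=K^t$. The labels of the edges with at most one endpoint in $K$ are independent. They are uniform on $(t,1]$ for edges touching $K$, and uniform on $[0,1]$ for the rest. Fix a finite set $F\subseteq K\cap H$ with $|F|\geq N$. For $x\in F$ and $g\in B_n$, let $\mathscr E(x,g)$ be the event that $xg$ lies in $K$ or is joined to $K$ by a $(t+\eps)$-open path in $xU_g$. Let $Z$ be the number of these events that occur. Each element of $H$ equals $xg$ for at most $|F|$ pairs $(x,g)$, so $|K^{t+\eps}\cap H|\geq Z/|F|$.

Each event has probability at least $\eps a^n$. Indeed, suppose that $xg\notin K$. If we resampled the edges touching $K$, then by \eqref{eq:tube} there would be a $q$-open path from $xg$ to $x$ in $xU_g$ with probability at least $a^n$. Until the step at which it first enters $K$, this path uses no resampled edge. So with probability at least $a^n$, the $q$-open edges not touching $K$ join $xg$ within $xU_g$ to a neighbour of $K\cap xU_g$. Given these edges, the one further edge needed is $(t+\eps)$-open with probability at least $\eps$. Thus $\E Z\geq\eps a^n|F||B_n|$.

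The events $\mathscr E(x,g)$ and $\mathscr E(x',g')$ are independent unless $xU_g$ meets $x'U_{g'}$, that is, unless $x'\in xU_gU_{g'}^{-1}$. So each event is independent of all but at most $n^2|U|^2|B_n|$ of the events, and $\operatorname{Var}Z\leq n^2|U|^2|B_n|\,\E Z$. By Chebyshev's inequality,
\[
\P\bigl(Z<\tfrac12\E Z\bigr)\leq\frac{4n^2|U|^2|B_n|}{\E Z}\leq\frac{4n^2|U|^2}{\eps a^nN}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth} in case (i)]
Fix a large $n_0$. Set $t_{n_0}=q$ and $t_{n+1}=t_n+2^{-n}$, so that $t_\infty=\lim t_n<p$. Let
\[
\theta_n=\P\bigl(|K^{t_n}\cap H|\geq(4/a)^n\bigr).
\]
Then $\theta_{n_0}>0$, since $H$ is infinite and $q>0$. For $n\geq n_0$, \eqref{eq:growth} gives $\frac122^{-n}a^n|B_n|\geq(4/a)^{n+1}$. Lemma \ref{lem:sprinkle} with $\eps=2^{-n}$ and $N=(4/a)^n$ therefore yields
\[
\theta_{n+1}\geq\bigl(1-4|U|^2n^22^{-n}\bigr)\theta_n.
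\]
For large $n_0$ these factors are positive and so is their product. Hence $\P(|K^{t_\infty}\cap H|=\infty)\geq\inf_n\theta_n>0$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}(i), and hence of Theorem \ref{thm:lamp}.

\subsection{Growth along a subsequence}

\begin{proof}[Proof of Proposition \ref{prop:growth} in case (ii)]
Fix $t\in(q,p)$ and suppose that $G_t$ a.s.\ has no $H$-infinite cluster. Let $\Lambda=\langle S,H\rangle$, in which $H$ is normal. Throughout this proof, clusters are taken in the subgraph induced by $\Lambda U$. By \eqref{eq:growth} and \eqref{eq:tube}, we have $\E_q|K_o\cap H|\geq\sup_na^n|B_n|=\infty$. We will show that this expectation is finite.

For any vertices $v,w$, translating the term indexed by $h$ by $h^{-1}$ gives
\begin{equation}\label{eq:mtp}
\sum_{h\in H}\P_t\bigl(v\leftrightarrow hw,\ |K_v\cap Hv|\leq k\bigr)=\E_t\bigl[|K_w\cap Hv|;\ |K_w\cap Hv|\leq k\bigr]\leq k.
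\end{equation}
Taking $v=o$ shows that $K_o\cap Hw$ is a.s.\ finite. By Harris's inequality, so is $K_w\cap Hw$ for each $w\in U$. By normality, each $|K_v\cap Hv|$ has the law of one of these finitely many variables. Colour each point of $H$ green independently with probability $\lambda>0$. By \eqref{eq:mtp} with $w=o$,
\[
\P_t(K_v\text{ contains a green point})\leq\P_t(|K_v\cap Hv|>k)+\lambda k\leq1-q/t
\]
for every $v$, provided that we take $k$ large and then $\lambda$ small.

We conclude as in \cite{V}. Let $\mathscr N$ be the event that $K_o$ contains no green point. Explore $K_o$ breadth-first, one edge at a time, without looking at colours. Condition on the history, and let $e$ be the next edge, leading from the explored cluster to a vertex $v$. Let $\mathscr N_1$ and $\mathscr N_2$ be the events that no green point can be reached from the explored cluster and from $v$, respectively, along unexplored open edges other than $e$. If $e$ is closed then $\mathscr N=\mathscr N_1$, and if $e$ is open then $\mathscr N=\mathscr N_1\cap\mathscr N_2$. Harris's inequality gives $\P_t(\mathscr N_2\mid\mathscr N_1)\geq q/t$. So given $\mathscr N$ and the history, $e$ is open with probability at least $q$. It follows that the law of $K_o$ under $\P_t(\,\cdot\mid\mathscr N)$ dominates its law under $\P_q$, and
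\[
\E_q|K_o\cap H|\leq\E_t\bigl[|K_o\cap H|\bigm|\mathscr N\bigr]\leq\frac tq\,\sup_{j\geq1}j(1-\lambda)^j<\infty.\qedhere
\]
\end{proof}

\section{A one-ended group with $p_u=1$}\label{sec:example}

In this section we prove Theorem \ref{thm:example}. We build an increasing sequence of groups acting properly on trees, and arrange that each step barely increases the connection probabilities we are tracking. Limits of splittings over larger and larger finite subgroups are familiar from the work of Dunwoody \cite{D}.

\subsection{Stages and their extensions}

Let $S_0$ be the standard pair of generators of $A_0=\Z_3*\Z_3$.

\begin{defn}
A \textbf{stage} consists of the following data:
\begin{itemize}
\item a group $A\supseteq A_0$ acting on a locally finite tree $T$, with finitely many orbits and finite vertex stabilizers $A_t$;
\item a geodesic path $x,v,y$ in $T$ such that $D=A_x\cap A_y$ satisfies $A=\langle S_0,D\rangle$;
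\item elements $\alpha\in A_x$ and $\beta\in A_y$ of order three that commute with $D$ and move $v$.
\end{itemize}
\end{defn}

The group $A_0$, acting on its subdivided Bass--Serre tree, is a stage with $D$ trivial. In any stage, the translates of $[x,y]$ under $\langle\alpha,\beta\rangle$ form a leafless subtree that $D$ fixes pointwise.

The \textbf{graph} $X$ of a stage has vertex set $A/D$, root $o=D$, and an edge joining $gD$ to $gsD$ for each $(g,s)\in A\times S_0$. It is connected and locally finite, and maps to $T$ by $\pi(gD)=gv$. For an edge $e$ of $T$, let $\Pi_e$ be the set of edges of $X$ whose endpoints are mapped to opposite sides of $e$. These cutsets have bounded size, and each edge of $X$ lies in boundedly many of them. Passing to a disjoint subfamily, we find for each $p<1$ a constant $c>0$ such that every geodesic $J$ in $T$ satisfies
\begin{equation}\label{eq:cuts}
\P_p(\Pi_e\text{ contains an open edge for every }e\in J)\leq\exp(-c|J|).
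\end{equation}
In particular, $\inf_\xi\tau^X_p(o,\xi)=0$.

\medskip
\noindent\textbf{Adding lamps.}
Choose $r\geq1$ so large that the ball $B(v,r)$ in $T$ meets every orbit. Put $R=r+1$ and
\[
W=\bigl\langle z_t\ (t\in T)\bigm|z_t^3=1,\ [z_t,z_{t'}]=1\text{ if }d(t,t')\leq2R\bigr\rangle,\qquad A'=W\rtimes A,
\]
where $A$ permutes the generators. Killing generators shows that the subgroups generated by two sets of generators intersect in the subgroup generated by their intersection. In particular, each element of $W$ has a well-defined finite support.

The group $W$ is the tree product over $T$ of the finite abelian groups $W_t=\langle z_s:s\in B(t,R)\rangle$, amalgamated along the intersections of neighbouring groups. Hence $A'$ acts on the corresponding locally finite Bass--Serre tree $T'\supseteq T$ with finitely many orbits, and $A'_t=W_t\rtimes A_t$ for $t\in T$. Since $B(x,R)\cap B(y,R)=B(v,r)$, we have
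\[
D^*:=A'_x\cap A'_y=\langle z_t:t\in B(v,r)\rangle\rtimes D.
\]
Take a vertex $x'\in T$ that is fixed by $D$ and has $d(x',x)=R$ and $d(x',v)=R+1$. Then $z_{x'}$ fixes $x$, moves $v$, and commutes with $D^*$. The same can be done at $y$. Also $A'=\langle A,D^*\rangle$, by the choice of $r$.

For any $u\in\langle\alpha,\beta\rangle$, translating these data by $u$ makes $A'$ a stage with finite subgroup $D'=uD^*u^{-1}$. Indeed $A\cap D'=D$, so $\langle S_0,D'\rangle$ contains $A$, and hence $D^*$. The graph $X'$ of the new stage contains $X$.

\begin{prop}\label{prop:local}
Fix a stage and a radius $r$ as above. There is a sequence of choices of $u$ along which
\[
\limsup\tau_p^{X'}(o,\xi)\leq\tau^X_{p'}(o,\xi)\qquad\text{for all }\xi\in X\text{ and }0<p<p'<1.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:example} given Proposition \ref{prop:local}]
Starting from $A_0$, we extend repeatedly, with parameters $r_n$ and $u_n$, and index the data of the $n$th stage by $n$. Let $\gamma_0$ be the identity, and let $\gamma_{n+1}=\gamma_n$ for even $n$ and $\gamma_{n+1}=\gamma_nu_n^{-1}$ for odd $n$. Let $L_n$ be the length of $\gamma_n\in A_n$ as a word in $S_0\cup D_n$. At step $n$, first choose an admissible radius with
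\begin{equation}\label{eq:r}
r_n\geq n+d(v_0,\gamma_nv_n)\qquad\text{and}\qquad r_n\geq L_n(4\log_2|D_n|+8).
\end{equation}
Then use Proposition \ref{prop:local} to choose $u_n$, and \eqref{eq:cuts} to choose a vertex $\xi_{n+1}\in X_{n+1}$, so as to pass from $n$ to $n+1$ in the inequalities
\begin{equation}\label{eq:small}
\tau^{X_n}_{p_{j,n}}(o,\xi_j)<1/j\quad(1\leq j\leq n),\qquad\text{where }p_{j,n}=1-2^{-j}+2^{-n-1}.
\end{equation}
Let $A_\infty$, $D_\infty$ and $X_\infty$ be the increasing unions. The finite groups $H_n=\gamma_nD_n\gamma_n^{-1}$ also increase, and we let $H$ be their union.

We embed $D_\infty$ in a finitely generated group by the method of \cite{HNN}. List its elements as $d_1,d_2,\ldots$ so that each $D_n$ is an initial segment. In the free group $F$ on $\mathsf a,\mathsf b,\mathsf c$, let $w_i$ be the binary expansion of $i$ written in the letters $\mathsf a,\mathsf b$, and let $c_i=w_i\mathsf cw_i^{-1}$. Both $(c_i)$ and $(d_ic_i)$ freely generate subgroups of $D_\infty*F$. So we can form the HNN extension $P$ with relations $\mathsf tc_i\mathsf t^{-1}=d_ic_i$. It is generated by $\mathsf a,\mathsf b,\mathsf c,\mathsf t$, and $d_i$ has length at most $4\log_2i+8$. Define
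\[
\Gamma=A_\infty*_{D_\infty}(P\times\Z).
\]
Let $S$ consist of $S_0$, the five generators of $P\times\Z$, their inverses, and the identity.

\emph{Growth.} We have $|H_{n+1}|=|D_{n+1}|\geq3^{r_n}$. By \eqref{eq:r}, $\gamma_n\in S^{r_n}$. So for even $n$, every element of $H_{n+1}=\gamma_nD_{n+1}\gamma_n^{-1}$ has length at most $6\log_2|H_{n+1}|+8$. Hence $\limsup_m|S^m\cap H|^{1/m}\geq2^{1/6}$.

\emph{$wq$-normality.} Let $I\supseteq H$ be a subgroup that contains every $g$ with $|I\cap gIg^{-1}|=\infty$. For odd $n$, the group $H_{n+1}=\gamma_nD_n^*\gamma_n^{-1}$ contains all the new generators $z_t$ with $d(v_0,t)\leq n$, by \eqref{eq:r}. Given $g\in A_\infty$, it therefore contains both $z_{v_0}$ and $gz_{v_0}g^{-1}=z_{gv_0}$ when $n$ is large. These elements are new for each $n$, so $H\cap gHg^{-1}$ is infinite. Thus $I\supseteq A_\infty$. Next, $I$ contains the factor $\Z$, which commutes with $D_\infty$. Finally, $I$ contains $P$, which commutes with $\Z$. So $I=\Gamma$.

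\emph{The value of $p_u$.} Contract each left coset of $P\times\Z$ in the Cayley graph $G$ of $\Gamma$. This can only increase connection probabilities. The result consists of copies of $X_\infty$ glued at cut vertices in the pattern of the Bass--Serre tree, so a self-avoiding path between two vertices of one copy stays in that copy. By \eqref{eq:small}, $\tau^{X_\infty}_p(o,\xi_j)\leq1/j$ whenever $p\leq1-2^{-j}$. Hence $\inf_g\tau^G_p(o,g)=0$ for every $p<1$. By Harris's inequality, $p_u=1$.
\end{proof}

\begin{remark}
The group $\Gamma$ is one-ended by Stallings' theorem. Indeed, suppose that it acts without inversions on a tree whose edge stabilizers have bounded finite order. The infinite locally finite group $H$ fixes a vertex. The stabilizer $I$ of this vertex contains every $g$ with $|I\cap gIg^{-1}|=\infty$, so $I=\Gamma$.
\end{remark}

\subsection{Proof of Proposition \ref{prop:local}}

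We need two lemmas. The first, a standard kind of small cancellation estimate for random words, provides the elements $u$.

\begin{lemma}\label{lem:arms}
For every large even $\ell$ there is $u\in\langle\alpha,\beta\rangle$ such that $[v,uv]$ has length $\ell$ and shares at most $\ell/10$ edges with $g[v,uv]$ for every $g\in A\setminus D$.
\end{lemma}

\begin{proof}
Let $u=\alpha^{\pm1}\beta^{\pm1}\alpha^{\pm1}\cdots$ have $\ell/2$ letters, with independent fair signs. The geodesic $v=t_0,\ldots,t_\ell=uv$ then makes a fair choice between two vertices at every second step. If it shares more than $\ell/10$ edges with its translate by $g$, then $t_i=gt_{\sigma(i)}$ on an interval of that length, for some isometry $\sigma$ of $\Z$. If $\sigma$ is the identity, then $g$ fixes an $\langle\alpha,\beta\rangle$-translate of $[x,y]$, so $g\in D$.

Otherwise, after possibly inverting $g$ and $\sigma$, we have $t_i=gt_{\sigma(i)}$ and $\sigma(i)<i$ on an interval of length at least $\ell/30$. There are $O(\ell^2)$ choices for $\sigma$ and the first index $i_0$ of this interval. Given $t_0,\ldots,t_{i_0}$, there are boundedly many choices for $g$, and each determines the next $\lfloor\ell/30\rfloor$ steps. So $u$ fails with probability $O(\ell^22^{-\ell/60})$.
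\end{proof}

\begin{lemma}\label{lem:cycles}
There is a constant $M$, not depending on $u$, with the following property. For each $k\geq1$ there are at most $M^k$ relations
\[
g_0d_0g_1d_1\cdots g_kd_k=1\qquad(g_i\in A,\ d_i\in D^*)
\]
for which the cosets $g_0d_0\cdots g_id_iA$, $0\leq i\leq k$, are distinct. Each of them satisfies $\sum_id(v,g_iv)\leq Mk$.
\end{lemma}

\begin{proof}
The actions on $T'\supseteq T$ show that $A'$ is hyperbolic and that $A$ is quasiconvex in it. If $1\neq f\in W$, then $A\cap fAf^{-1}$ centralizes $f$, so it preserves the support of $f$ and is finite. Thus $A$ is almost malnormal. A non-elementary hyperbolic group is hyperbolic relative to any proper, almost malnormal, quasiconvex subgroup \cite[Theorem 7.11]{Bow}.

We may therefore apply \cite[Lemma 2.27]{Osin}. It gives a finite set $\Omega\subseteq A'$ and a constant $M_0$ such that, in any cycle of length $m$ in the Cayley graph of $A'$ with respect to $D^*\cup A$, the isolated $A$-components represent elements of $\langle\Omega\rangle$ of total $\Omega$-length at most $M_0m$. Here an $A$-component is a maximal subpath labelled by letters of $A$, and it is isolated if no other component lies in the same left coset of $A$. In our relations each nontrivial $g_i$ is an isolated component, so $\sum_i|g_i|_\Omega\leq M_0(2k+2)$. Both assertions follow.
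\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Take $u$ as in Lemma \ref{lem:arms}, with $\ell$ large. Constants $C$ below do not depend on $\ell$. The \textbf{arm} of a vertex $gD$ of $X$ is the geodesic $g[v,uv]$, and its \textbf{tip} is $guv$. Arms of distinct vertices of $X$ share at most $\ell/10$ edges. We extend $\pi$, arms and tips to $X'$ through the retraction $A'\to A$, which maps $D'$ onto $D$.

The edges of $X'$ are partitioned into translates of $X$, one for each left coset of $A$, which we call \textbf{sheets}. An \textbf{excursion} is a self-avoiding path in $X'$ between distinct vertices $a,b\in X$ that has no edge or interior vertex in $X$. It \textbf{passes over} the vertices and edges of $[\pi a,\pi b]$. A self-avoiding path with both ends in $X$ splits into edges of $X$ and excursions.

Given a vertex $a$ of a sheet $Y$, a \textbf{crossing} from $(a,Y)$ is a self-avoiding path in $X'$ that starts at $a$ with an edge of $Y$ and ends at a vertex $b\in Y$ such that $[\pi a,\pi b]$ contains the first half of the arm of $a$. Let $\rho_m$ be the $\P_p$-probability that there is an open crossing from $(a,Y)$ of length at most $m$. By symmetry it does not depend on $(a,Y)$.

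\emph{Step 1: excursions contain crossings.}
Consider an excursion starting at $a_0$. Inductively, let $Y_i$ be the sheet of the edge following $a_{i-1}$, and let $a_i$ be the last vertex of the excursion in $Y_i$. This stops at the endpoint $a_k$, and we call $k$ the \textbf{order} of the excursion. The sheets $X,Y_1,\ldots,Y_k$ are distinct.

For $h\in A'$ write $[h]$ for the vertex $hu^{-1}D'$. Then $[h]=[h']$ exactly when $h^{-1}h'\in D^*$, and the vertices of the sheet of a coset of $A$ are the $[h]$ with $h$ in that coset. We can therefore find $h\in A$ and a relation as in Lemma \ref{lem:cycles} such that
\[
a_i=[hg_0d_0\cdots g_i]\qquad\text{and}\qquad Y_i=hg_0d_0\cdots g_{i-1}d_{i-1}X.
\]
The tips of $a_0$ and $a_k=[h]$ are at distance $d(v,g_0v)\leq Mk$. So $[\pi a_0,\pi a_k]$ has length at most $2\ell+Mk$. Given the relation, there are thus at most $C\ell k$ choices of $h$ for which the excursion passes over a given vertex $t$.

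For $i\geq1$, the tips of $a_{i-1}$ and $a_i$ are at distance $d(v,g_iv)$, which is at most $2M$ for at least $\lceil k/2\rceil$ values of $i$. These are distinct vertices of one sheet, so their arms share at most $\ell/10$ edges. For such $i$, the geodesic $[\pi a_{i-1},\pi a_i]$ therefore contains all but the last $\ell/10+2M$ edges of the arm of $a_{i-1}$. The part of the excursion from $a_{i-1}$ to $a_i$ is then a crossing from $(a_{i-1},Y_i)$. By the BK inequality \cite{vdBK},
\begin{equation}\label{eq:exc}
\P_p(\text{an open excursion of order $k$ and length at most $m$ passes over }t)\leq C\ell kM^k\rho_m^{\lceil k/2\rceil}.
\end{equation}
If $\rho_m\leq\ell^{-5}$, the right side sums to at most $C\ell^{-4}$ over $k\geq1$, and to at most $C\ell^{-9}$ over $k\geq3$.

\emph{Step 2: crossings are rare.}
We show by induction that $\rho_m\leq\ell^{-5}$, starting from $\rho_0=0$. Consider an open crossing from $(a,X)$ of length at most $m+1$, and let $J$ be the first half of the arm of $a$. The excursions of the crossing have length at most $m$, and none has $a$ as an endpoint. For each edge $e$ of $J$, either one of these excursions passes over $e$ or $\Pi_e$ contains an open edge.

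By Step 1 and the BK inequality, the probability that two edge-disjoint open excursions of length at most $m$ pass over vertices of $J$ is at most $C\ell^{-6}$. The probability that one of order at least three does so is at most $C\ell^{-8}$. Outside these events, at most one excursion of the crossing passes over edges of $J$, and its order is at most two. The geodesic it passes over lies in the union of the arms of two vertices other than $a$ and a path of length at most $2M$. So it covers an interval of $J$ of length at most $\ell/5+2M\leq\ell/4$, and misses either the first or the last $\lfloor\ell/8\rfloor$ edges of $J$. By \eqref{eq:cuts},
\[
\rho_{m+1}\leq C\ell^{-6}+C\ell^{-8}+2\exp(-c\lfloor\ell/8\rfloor)\leq\ell^{-5}.
\]
Let $\mathscr A_t$ be the event that some open excursion passes over $t$. Letting $m\to\infty$ in \eqref{eq:exc} gives $\P_p(\mathscr A_t)\leq\delta:=C\ell^{-4}$ for every $t\in T$.

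\emph{Step 3: sprinkling replaces excursions.}
Root $T$ at $v=\pi o$. For $t\neq v$, let $T_t$ be the subtree of descendants of $t$, including $t$, and let $e(t)$ be the edge from $t$ to its parent. Since $T$ has finitely many orbits of edges, we can choose connected edge sets $E_t\supseteq\Pi_{e(t)}$ in $X$, independently of $\ell$, such that $|E_t|\leq C$ and each edge lies in at most $C$ of them.

Except with probability $C\delta$, none of the events $\mathscr A_t$ with $t\in[v,\pi\xi]$ occurs. Suppose that this is so, and that an open self-avoiding path joins $o$ to $\xi$ in $X'$. Among the vertices that its excursions pass over, let $\mathcal M$ be the set of those with no proper ancestor of this kind. The trees $T_t$, $t\in\mathcal M$, are disjoint and contain neither $v$ nor $\pi\xi$. The geodesic that an excursion passes over lies within one of them. Hence the events $\mathscr A_t$, $t\in\mathcal M$, occur disjointly. Moreover, the successive visits of the path to $X$ enter and leave $\pi^{-1}(T_t)$ only through edges of $\Pi_{e(t)}$. So opening the sets $E_t$, $t\in\mathcal M$, joins $o$ to $\xi$ within $X$.

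Condition on the edges of $X$, which are independent of the events $\mathscr A_t$. This determines the family of finite sets $\mathcal M$ for which opening the sets $E_t$, $t\in\mathcal M$, joins $o$ to $\xi$. The probability that the events indexed by some such $\mathcal M$ occur disjointly does not decrease if each $\mathscr A_t$ is given its own independent configuration. This is the edge-splitting argument of \cite{vdBK}: restrict to finitely many edges and indices $t$, and replace one edge at a time by independent copies, one for each $t$. Given all other variables, if the event held with the edge closed then it still holds. If it needed the edge to be open, then it now holds as soon as one particular copy is open.

We may thus open the sets $E_t$ independently, each with probability $\delta$. This is dominated by Bernoulli percolation with parameter $C\delta^{1/C}$, as one sees by tossing a coin of bias $\delta^{1/C}$ for each pair $(t,e)$ with $e\in E_t$. Therefore
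\[
\tau_p^{X'}(o,\xi)\leq\tau^X_{p+C\delta^{1/C}}(o,\xi)+C\delta,
\]
and the proposition follows on letting $\ell\to\infty$.
\end{proof}

\end{document}
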